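\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\V{\mathcal{V}}
\def\cF{\mathcal{F}}
\def\eps{\varepsilon}
\def\one{\mathbf{1}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}

\title{Mixing many columns of the upper triangular matrix walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The upper triangular matrix walk moves an $n\times n$ unitriangular matrix over a finite field by adding random multiples of adjacent rows. Each column performs an East process and mixes at time $n/v$, where $v$ is the velocity of the East front. We prove that the last $k$ columns mix jointly at time $(1+o(1))n/v$ if and only if $k=o(n)$. For fixed $k$ we find the limit profile, which is expressed through the asymmetric exclusion process. For every $k\to\infty$ with $k=o(n)$ we find the second term of the mixing time, an explicit multiple of $\sqrt{kn}$. The proofs follow the pivots of the column space.
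\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the joint mixing of columns in the upper triangular matrix walk, a basic random walk on a nilpotent group \cite{St}, \cite{PS}. A single column is a well-understood particle system, the East process. All the columns are driven by the same randomness, however, so their evolutions are strongly dependent. We determine the delay that this dependence causes, for any sublinear number of columns.

Fix a finite field $\F$ with $q$ elements. The walk takes place on the upper triangular $n\times n$ matrices over $\F$ with ones on the diagonal. For each $i<n$, at rate one, a uniformly random multiple of row $i+1$ is added to row $i$. Any set of columns is itself a Markov chain, with uniform stationary distribution. Write $d_{n,k}(t)$ for the total variation distance from stationarity of the last $k$ columns at time $t$, maximized over initial states. Write $t_{n,k}(\eps)$ for the first time that $d_{n,k}\le\eps$.

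When $k=1$, the highest nonzero entry of the column climbs with a velocity $v>0$ and has Gaussian fluctuations with variance $\sigma^2$ per unit time \cite{Bl}, \cite{GLM}. These two constants depend only on $q$, and they turn out to determine the answer for all $k=o(n)$. Put
\[ p=\frac q{q+1},\qquad \gamma=2p-1=\frac{q-1}{q+1},\qquad c_q=\sigma v^{-3/2}.\]
Consider the asymmetric simple exclusion process (ASEP) on $\Z$ with rate $p$ to the right and $1-p$ to the left, started with a particle at each site $x\le0$. Let $N(u)$ be the limit in law, as $t\to\infty$, of the number of particles to the right of $\gamma t+u\sqrt t$. Tracy and Widom computed this law \cite{TW}. Define
\[ G_k(s)=\E\prod_{i=0}^{k-1}\bigl(1-q^{\,i-N(-s)}\bigr).\]

\begin{theorem*}
If $k$ and $s\in\mathbb R$ are fixed and $n\to\infty$, then
\[ d_{n,k}\bigl(n/v+s\,c_q\sqrt n\,\bigr)\longrightarrow 1-G_k(s).\]
If $k\to\infty$ and $k=o(n)$, then for each $\eps\in(0,1)$
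\[ t_{n,k}(\eps)=n/v+(2+o(1))\,c_q\sqrt{\gamma kn}.\]
\end{theorem*}

This is Theorem \ref{main}. The function $G_1$ is the Gaussian distribution function, while $G_k$ rescales to the Tracy--Widom GUE law as $k\to\infty$ (Corollary \ref{gue}). Corollary \ref{iff} shows that the last $k$ columns mix at time $(1+o(1))n/v$ exactly when $k=o(n)$. We do not determine the leading constant when $k$ is proportional to $n$.

Peres and Sly proved that the whole matrix mixes in time of order $n$ \cite{PS}. Ganguly, Lubetzky and Martinelli proved cutoff for one column \cite{GLM}. The closest earlier work is by Ganguly and Martinelli \cite{GM}. They bounded the mixing time of $k$ columns by $n/v+Ck2^k\sqrt n\log^2n$, and observed that their method cannot go beyond about $\frac12\log n$ columns. They also asked whether the whole matrix mixes at time $(1+o(1))n/v$, and gave numerical evidence against it. The Theorem replaces their bound by the true asymptotics and gives the exact range of $k$ in which the East time persists. In particular their question has a negative answer.

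Several ideas are borrowed. The reduction of mixing to a spanning condition is due to \cite{PS}, and we apply it to rows as in \cite{NS}. ASEP is known to arise from random walks on flags over $\F$ through the Hecke algebra \cite{DR}, \cite{Bu}. Our row operations do not satisfy the Hecke relations, and ASEP enters only through a common scaling limit, the Brownian particles with asymmetric collisions of \cite{KPS} and \cite{SS}. The term of order $\sqrt{kn}$ is analogous to the universal edge asymptotics of directed percolation \cite{Ma}.

Section 2 collects facts about fronts, exclusion processes and rows. Section 3 finds the scaling limit of the pivots of a subspace of fixed dimension. Section 4 cuts time into blocks to pass to growing dimension, and Section 5 deduces the results on mixing. Constants $c,C$ depend only on $q$ unless stated otherwise.

\section{Background and definitions}

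We first realize all columns on one probability space. We then state the two external results on particle systems that we use, Lemmas \ref{glm} and \ref{tw}. The last subsection relates mixing to pivots.

\subsection{Fronts and pivots}

Number the rows from the bottom and call them \emph{sites}. Let $\V$ be the space of vectors $b\in\F^{\Z}$ that vanish at all sufficiently large sites. The \emph{front} $\phi(b)$ of a nonzero $b$ is the largest site at which $b$ is nonzero. For real $y$ let $F_y$ be the subspace of vectors that vanish at all sites greater than $y$.

Each $x\in\Z$ indexes a \emph{bond} carrying a rate one Poisson clock. Each ring has an independent uniform label $a\in\F$, and it replaces $b(x+1)$ by $b(x+1)+ab(x)$. In a bounded time interval there are silent bonds arbitrarily far in both directions. So the rings in $(s,t]$ define a linear bijection $\Phi_{s,t}$ of $\V$. Write $b_t=\Phi_{0,t}b$, and let $\cF_t$ be the filtration of rings and labels.

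The $j^{th}$ column from the right has entry $1$ at site $j$, its \emph{source}, and vanishes at lower sites. It evolves as the restriction of such a vector $b_t$ to the sites $1,\dots,n$.

The nonzero vectors of a $k$-dimensional subspace $B\subset\V$ have exactly $k$ distinct fronts $x_1>\dots>x_k$, the \emph{pivots} of $B$. The number of vectors with front $x_j$ is
\begin{equation}\label{mult}
m_j=(q-1)q^{k-j}.
\end{equation}
Write $x_j(t)$ for the pivots of $\Phi_{0,t}B$. The number of pivots greater than $y$ is the dimension of the image of $\Phi_{0,t}B$ in $\V/F_y$.

\subsection{The East process}

The support of $b_t$ is an East process. If $b_t(x)\ne0$, then site $x+1$ is refreshed at rate one and becomes nonzero with probability $1-1/q$. Let $\eta_t(x)=\one\{b_t(\phi(b_t)+x)\neq0\}$ for $x<0$. This process seen from the front is a Feller process on the compact space $\Omega=\{0,1\}^{\Z_{<0}}$. The front jumps by $+1$ at rate $1-1/q$ and by $-1$ at rate $\eta_t(-1)/q$. Its drift is therefore $g(\eta)=1-1/q-\eta(-1)/q$. The following is proved in \cite[Section 3]{GLM}, which quantifies \cite{Bl}.

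\begin{lemma}\label{glm}
There are a probability measure $\nu$ on $\Omega$ and $\alpha>0$ such that
\[\sup_{\eta\in\Omega}|\E_\eta f(\eta_t)-\nu(f)|\le C_f\,e^{-t^\alpha}\]
for every $f$ depending on finitely many sites. The velocity $v=\nu(g)$ is positive.
\end{lemma}

We apply the usual corrector construction. The function
$\chi(\eta)=\int_0^\infty(\E_\eta g(\eta_t)-v)\,dt$
is continuous on $\Omega$, being a uniform limit of continuous functions. For each $b\neq0$ the process
\[M^b_t=\phi(b_t)-vt+\chi(\eta_t)\]
is an $\cF_t$-martingale. Put $D^b_m=M^b_{m+1}-M^b_m$ for integers $m$.

\begin{lemma}\label{front}
The following hold uniformly in the nonzero vectors $b,b'$.
\begin{enumerate}
\item Given $\cF_m$, the variable $|D^b_m|$ is stochastically bounded by a constant plus a Poisson variable of mean one.
\item For $|\theta|\le1$ we have $\E\exp\bigl(\theta(\phi(b_t)-\phi(b)-vt)\bigr)\le Ce^{C\theta^2t}$.
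\item There is $\sigma>0$ such that $T^{-1}\sum_{m<T}\E[(D^b_m)^2\mid\cF_m]\to\sigma^2$ in $L^1$.
\item $\E[D^b_0D^{b'}_0]\to0$ as $|\phi(b)-\phi(b')|\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
The front jumps at rate at most one and $\chi$ is bounded, which gives (1). Hence $\E[e^{\theta D^b_m}\mid\cF_m]\le e^{C\theta^2}$ for $|\theta|\le1$, which gives (2).

The function $w(\eta)=\E_\eta D_0^2$ is continuous. It is positive, because the front can advance arbitrarily far in unit time. By Lemma \ref{glm}, $\E_\eta w(\eta_t)\to\nu(w)$ uniformly in $\eta$. Expanding the second moment of $T^{-1}\sum_{m<T}(w(\eta_m)-\nu(w))$ gives (3) with $\sigma^2=\nu(w)$.

For (4), approximate $\chi$ uniformly by a function of finitely many sites. The value at a site at time one does not depend on rings beyond the nearest silent bond below it. Together with (1), this shows that $D_0^b$ is within $o(1)$ in $L^2$, as $R\to\infty$, of a function of the rings and labels within distance $R$ of $\phi(b)$. The two approximations have mean $o(1)$, and they are independent when the fronts are more than $2R$ apart.
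\end{proof}

\subsection{Exclusion processes}

Given a path $\beta$ in $\mathbb R^k$ starting at $0$ and numbers $\xi_1\ge\dots\ge\xi_k$, consider the system
\begin{equation}\label{skor}
Y_j=\xi_j+\beta_j+(1-p)L_j-pL_{j-1},\qquad Y_1\ge\dots\ge Y_k .
\end{equation}
Here $L_0=L_k=0$, and each other $L_j$ is nondecreasing, starts at $0$, and increases only when $Y_j=Y_{j+1}$. The gaps $Y_j-Y_{j+1}$ solve a Skorokhod problem in the orthant. Its reflection matrix is $I-Q$, where $Q$ has entries $p$ and $1-p$ next to the diagonal and has spectral radius less than one. By the contraction argument of Harrison and Reiman \cite{HR}, there is a unique solution, and it is Lipschitz in $(\xi,\beta)$ for the supremum norm. Let $Y^{k,\xi}$ be its value at time $1$ when $\beta$ is a standard Brownian motion, and put $Y^k=Y^{k,0}$.

\begin{lemma}\label{asep}
Let $X_1>\dots>X_k$ be the particles of a $k$-particle ASEP.
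\begin{enumerate}
\item If $X(0)/\sqrt T\to\xi$, then $\bigl((X_j(T)-\gamma T)/\sqrt T\bigr)_j$ converges in law to $Y^{k,\xi}$.
\item If $k'\le k$ and $\xi\ge0$, then $Y_{k'}^{k',\xi}$ stochastically dominates $Y^k_k$.
\item Let $N_t^k(y)$ count the particles to the right of $y$ when the initial sites are $-k+1,\dots,0$, allowing $k=\infty$. There is a coupling with
$\E|q^{-N^k_t(y)}-q^{-N^\infty_t(y)}|\le q^{-k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L_j(t)$ be the time that particles $j$ and $j+1$ spend adjacent. Then $X_j+j-\gamma t$ solves \eqref{skor}, where the $\beta_j$ are orthogonal martingales with unit jumps and brackets $t-(1-p)L_j-pL_{j-1}$. The Lipschitz property gives $\E L_j(T)=O(\sqrt T)$. So the rescaled $\beta$ converges to Brownian motion, which proves (1); compare \cite{KPS}.

The basic coupling preserves both inclusion of configurations and the coordinatewise order of particle positions. This gives (2), and also $N^k_t\le N^\infty_t$.

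Since $p/q=1-p$, the generator sends $Z(y)=q^{-N(y)}$ to
$pZ(y-1)+(1-p)Z(y+1)-Z(y)$. This is G\"artner's transform \cite{Ga}. Thus $\E Z_t(y)$ is an average of the values $Z_0(\cdot)$. For the two systems in (3) these values differ by at most $q^{-k}$.
\end{proof}

The first assertion below is from \cite{TW} and the second from \cite[Section 2]{N}.

\begin{lemma}\label{tw}
As $t\to\infty$, the count $N^\infty_t(\gamma t+u\sqrt t)$ converges in law to a variable $N(u)$. If $s=\sqrt\gamma\,(2\sqrt M+zM^{-1/6})$ and $M\to\infty$, then $\P(N(-s)\ge M)\to F_{\mathrm{GUE}}(z)$.
\end{lemma}

Put $h(z)=\max(z,0)^2/(4\gamma)$. For fixed $z>0$ the lemma implies
\begin{equation}\label{lln}
\lambda^{-2}N(-z\lambda)\longrightarrow h(z)\quad\text{in probability as }\lambda\to\infty .
\end{equation}

\subsection{Rows}

Fix $k$ columns of the walk and their initial state. For $2\le x\le n$, take those columns whose source is less than $x$ and set their initial entries at sites $\ge x$ to zero. Let $B^{<x}\subset\V$ be their span.

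\begin{lemma}\label{rows}
The distance of these columns from stationarity at time $t$ is at most
\[\P\bigl(\phi(b_t)<x\text{ for some }x\le n\text{ and some nonzero }b\in B^{<x}\bigr).\]
\end{lemma}

\begin{proof}
The row at site $x$ has $k_x=\dim B^{<x}$ free entries. Let $E_x$ be the event that the values of the row at site $x-1$, read at the rings of bond $x-1$, span $\F^{k_x}$. Condition on the rings and labels of lower bonds and on the ring times of bond $x-1$. This determines the lower rows and all $E_{x'}$ with $x'\le x$. On $E_x$, the row at site $x$ at time $t$ is a surjective affine function of the labels of bond $x-1$, so it is uniform.

By induction, the law of the columns restricted to $\bigcap E_x$ is bounded above by the uniform law. The distance is therefore at most $\P(\bigcup E_x^c)$. If $E_x$ fails, some nonzero $b\in B^{<x}$ has $b_s(x-1)=0$ at every ring of bond $x-1$. Its front then stays below $x$.
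\end{proof}

\begin{corollary}\label{sandwich}
Consider the last $k=o(n)$ columns at a time $t\sim n/v$.
\begin{enumerate}
\item From any initial state, the distance from stationarity is at most $\P(x_k(t)<n)+o(1)$, where the pivots are those of $B=B^{<\lfloor n/2\rfloor}$.
\item If $B$ is spanned by the unit vectors $e_1,\dots,e_k$ and $m\le n-k$, then $d_{n,k}(t)\ge\P(x_k(t)\le n-m)-q^{k-m}$.
\end{enumerate}
\end{corollary}

\begin{proof}
In Lemma \ref{rows}, suppose that $x\le3n/4$ or $\phi(b)\ge n/4$. Then the front advances by less than $3n/4$, which has probability at most $Ce^{-cn}$ by Lemma \ref{front}(2). There are at most $nq^k$ pairs $(x,b)$. Every remaining $b$ lies in $B$. This proves (1).

For (2), start at the identity. If $x_k(t)\le n-m$, then the top $m$ rows of the $k$ columns have rank less than $k$. This has stationary probability at most $q^{k-m}$.
\end{proof}

\section{Pivots in fixed dimension}

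We now show that the pivots have the same scaling limit as ASEP. No description of their collisions is needed. The front of every vector in the subspace is nearly a martingale after centering, and the multiplicities \eqref{mult} then force the reflection rule.

\begin{proposition}\label{limit}
Fix $k$ and let $T\to\infty$. Let $B=B_T$ be $k$-dimensional subspaces with $x_j(0)/(\sigma\sqrt T)\to\xi_j$. Then
\[\Bigl(\frac{x_j(T)-vT}{\sigma\sqrt T}\Bigr)_{j\le k}\longrightarrow Y^{k,\xi}\quad\text{in law.}\]
No coordinate of the limit has an atom.
\end{proposition}

\begin{proof}
Choose bases and index the nonzero vectors of $B$ by $c\in\F^k\setminus\{0\}$. By Lemma \ref{front} and the martingale central limit theorem, the processes $M^c_{\lfloor sT\rfloor}/(\sigma\sqrt T)$, $0\le s\le1$, are jointly tight. In any subsequential limit $(W_c)$, each $W_c$ is a Brownian motion. By uniform integrability they are martingales in their joint filtration.

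The quadratic covariations converge along with the processes \cite[Section VI.6]{JS}. Lemma \ref{front}(4) therefore gives $\int\psi(W_c-W_{c'})\,d\langle W_c,W_{c'}\rangle=0$ for every bounded continuous $\psi$ that vanishes near $0$. Also $d\langle W_c-W_{c'}\rangle$ does not charge the zero set of $W_c-W_{c'}$, by the occupation times formula. Hence
\begin{equation}\label{cov}
d\langle W_c,W_{c'}\rangle=\one\{W_c=W_{c'}\}\,ds .
\end{equation}
Since $\chi$ is bounded, the rescaled pivots converge to processes $Y_1\ge\dots\ge Y_k$. At each time the list $(W_c)$ consists of $m_j$ copies of $Y_j$ for $j=1,\dots,k$. In particular $Y_j(1)$ has no atom.

\emph{The pivots do not stick.} Fix a plane $P\subset\F^k$ and consider the martingales $Z=M^c-M^{c'}$ for $c,c'\in P\setminus\{0\}$. At an integer time, let $x>x'$ be the two pivots of the corresponding subspace. Fix an integer $K\ge4\|\chi\|_\infty+1$. With probability bounded below, the following happens in the next unit of time: bonds $x-1$ and $x'$ are silent, and bonds $x,\dots,x+K-1$ ring once each, in that order, with nonzero labels. Then a vector with front $x$ advances by at least $K$, and a vector with front $x'$ does not advance. By Lemma \ref{front}(1), there are thus constants $c_0,C_0>0$ such that, from any state, with probability at least $c_0$ some $Z$ has an increment of size between $1$ and $C_0$.

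Let $r=\eps\sqrt T\ge C_0$ and $f(z)=\sqrt{r^2+z^2}$. This function is convex and $1$-Lipschitz, and $f''\ge1/(12r)$ on $[-2r,2r]$. Hence
\[\sum_Z\E[f(Z_{m+1})-f(Z_m)\mid\cF_m]\ge\frac{c_0}{24r}\,\one\{|Z_m|\le r\text{ for all }Z\}.\]
Take expectations and sum over $m<T$. The left side is $O(\sqrt T)$, so the expected number of $m$ for which all $|Z_m|\le r$ is $O(\eps T)$. Let $T\to\infty$ and then $\eps\to0$. The times at which all $W_c$ with $c\in P\setminus\{0\}$ coincide form a null set.

Two vectors with fronts $x_j$ and $x_{j+1}$ span a plane with exactly those pivots. So whenever $Y_j=Y_{j+1}$, such a coincidence occurs for some $P$. It follows that $Y_1>\dots>Y_k$ at almost every time.

\emph{The reflection rule.} The process $S_j=\sum_{i\le j}m_iY_i$ is the maximum of $\sum_{c\in I}W_c$ over sets $I$ of size $m_1+\dots+m_j$. The maximizing set is unique when $Y_j>Y_{j+1}$. Repeated use of Tanaka's formula gives
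\[S_j=S_j(0)+\sum_{i\le j}m_i\beta_i+A_j,\qquad \beta_i=\frac1{m_i}\sum_c\int\one\{W_c=Y_i\}\,dW_c,\]
with $A_j$ continuous and nondecreasing. The maximizing set is constant on any interval where $Y_j>Y_{j+1}$, so $A_j$ is constant there. Likewise $A_k=0$. By \eqref{cov} and L\'evy's theorem, $\beta$ is a standard Brownian motion in $\mathbb R^k$.

Put $L_j=A_j/((1-p)m_j)$. Since $m_{j-1}=qm_j$ and $q(1-p)=p$, the identity $m_jY_j=S_j-S_{j-1}$ is exactly \eqref{skor}. Uniqueness for that system identifies every subsequential limit.
\end{proof}

Define $R_{s,t}(x,y)$ to be the dimension of the image of $\Phi_{s,t}F_x$ in $\V/F_y$. It is finite and nondecreasing in $x$. It is the codimension in $F_x$ of the vectors carried into $F_y$, so
\begin{equation}\label{subadd}
R_{r,t}(x,z)\le R_{r,s}(x,y)+R_{s,t}(y,z).
\end{equation}
A \emph{uniform} vector of $F_x$ has independent uniform entries at the sites $\le x$. Given the rings and labels, its image in $\V/F_y$ is uniform in a space of dimension $R_{s,t}(x,y)$.

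\begin{lemma}\label{rank}
If $x=o(\sqrt T)$ and $y=vT+(u+o(1))\sigma\sqrt T$, then $R_{0,T}(x,y)\to N(u)$ in law. Moreover $\P(Y^k_k>-s)=G_k(s)$.
\end{lemma}

\begin{proof}
Write $R=R_{0,T}(x,y)$. Let $B$ be spanned by $k$ independent uniform vectors of $F_x$. Its pivots are within $O(1)$ of $x$ in probability, so Proposition \ref{limit} applies with $\xi=0$. Let $R^k\le R$ be the number of its pivots greater than $y$ at time $T$. By Lemma \ref{asep}(1), $R^k$ has the same limit in law as $N^k_T(\gamma T+u\sqrt T)$.

Now $\E q^{-R^k}$ is the probability that a uniform element of $B$ is carried into $F_y$. Every nontrivial combination of the spanning vectors is uniform in $F_x$, so this is at most $q^{-k}+\E q^{-R}$. Thus $\E|q^{-R^k}-q^{-R}|\le q^{-k}$. Compare with Lemma \ref{asep}(3) and let $k\to\infty$ to get the first claim.

Finally, $x_k(T)>y$ means that the images of the spanning vectors in $\V/F_y$ are linearly independent. Given $R$, this has probability $\prod_{i<k}(1-q^{i-R})$. Take $u=-s$ and let $T\to\infty$.
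\end{proof}

The next lemma says that, after a short time, any given vector is held back about as rarely as a uniform one.

\begin{lemma}\label{refresh}
Fix $K,U>0$, let $\tau$ be large, and put $\rho=\tau^{1/4}$. For every nonzero $b$, every $x\le\phi(b)$, and every $y$ with $|y-\phi(b)-v\tau|\le U\sqrt\tau$,
\[\E\bigl[\one\{\phi(b_\tau)\le y\}\,q^{\min(K,R_{\rho,\tau}(x,y))}\bigr]\le2 .\]
\end{lemma}

\begin{proof}
By monotonicity and translation we may assume $x=\phi(b)=0$. It suffices to treat sequences of $(\tau,b,y)$ for which $(y-v\tau)/(\sigma\sqrt\tau)$ has a limit $u$. Condition on the rings and labels in $(\rho,\tau]$. Let $\pi$ be the conditional probability that $\phi(b_\tau)\le y$, and let $\pi'=q^{-R_{\rho,\tau}(0,y)}$.

Take two independent vectors, each distributed either as $b_\rho$ or uniformly in $F_0$. Each lies in $F_{2\rho}$ with probability tending to one. The probability that it lies in any given coset of $F_{-\rho}$ tends to zero, uniformly in the coset. This is clear for a uniform vector. For $b_\rho$, the front is positive with high probability, and is then determined by the coset. By the case $k=1$ of Proposition \ref{limit}, it takes no single value with probability bounded below.

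With high probability the two vectors therefore span a plane with pivots $O(\rho)=o(\sqrt\tau)$. By Proposition \ref{limit}, the probability that $\Phi_{\rho,\tau}$ carries both into $F_y$ tends to $\P(Y^2_1\le u)$. So $\E\pi^2$, $\E\pi\pi'$ and $\E\pi'^2$ have the same limit, and $\E|\pi-\pi'|\to0$. The expectation in the statement is at most $1+q^K\E|\pi-\pi'|$.
\end{proof}

\section{Pivots in growing dimension}

In this section $k\to\infty$ and $t/k\to\infty$. Fix a large constant $\lambda$ and put
\[J=\lfloor k/\lambda^2\rfloor,\qquad\tau=t/J,\qquad\ell=\lambda\sigma\sqrt\tau .\]
Then $J\to\infty$, $\tau\to\infty$ and $J\ell\sim\sigma\sqrt{kt}$. We cut time into $J$ blocks of length $\tau$. Fix $z>0$. By Lemma \ref{rank} and \eqref{lln},
\begin{equation}\label{block}
\lambda^{-2}R_{0,\tau}(x,\,x+v\tau-z\ell)\longrightarrow h(z)
\end{equation}
in probability, uniformly in $x$, when first $\tau\to\infty$ and then $\lambda\to\infty$. The same holds for $R_{\rho,\tau}$ with $\rho=\tau^{1/4}$. So falling behind by $z\ell$ in each block imposes about $kh(z)$ linear conditions. The two lemmas below show that the critical lag is the solution $z=2\sqrt\gamma$ of $h(z)=1$.

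\begin{lemma}\label{slow}
Let $B$ be spanned by $e_1,\dots,e_k$ and let $0<a<2\sqrt\gamma$. With probability tending to one, $x_k(t)\le vt-a\sigma\sqrt{kt}$.
\end{lemma}

\begin{proof}
Fix $a<a_1<2\sqrt\gamma$, so that $h(a_1)<1$. Put $y_0=k$ and define integers $y_i$ recursively. Let $y'_i=y_{i-1}+\lfloor v\tau-a_1\ell\rfloor$. If $R_{(i-1)\tau,i\tau}(y_{i-1},y_i')<\lambda^2$, put $y_i=y'_i$. Otherwise call the block bad, and let $y_i$ be the largest front in $\Phi_{(i-1)\tau,i\tau}F_{y_{i-1}}$. In that case $R_{(i-1)\tau,i\tau}(y_{i-1},y_i)=0$.

By \eqref{subadd} we have $R_{0,t}(k,y_J)<J\lambda^2\le k$. Since $B\subset F_k$, this gives $x_k(t)\le y_J$.

The increments $y_i-y_{i-1}$ are independent and identically distributed. Let $\zeta$ be the largest front in $\Phi_{0,\tau}F_0$. The image of a uniform vector of $F_0$ has front $\zeta$ with conditional probability $1-1/q$. So $\E(\zeta-v\tau)^2\le C\tau$ by Lemma \ref{front}. Hence $y_i-y_i'$ has second moment $O(\ell^2)$, and
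\[\E(y_i-y'_i)\le C\sqrt\tau+a_1\ell\,\P(\text{the block is bad}).\]
By \eqref{block}, this is at most $(a_1-a)\ell/3$ if $\lambda$ and then $\tau$ are large. Chebyshev's inequality gives $y_J\le k+vt-\frac12(a+a_1)J\ell$ with probability tending to one. Finally $k=o(\sqrt{kt})$.
\end{proof}

\begin{lemma}\label{fast}
Let $a>2\sqrt\gamma$. Uniformly over $k$-dimensional subspaces $B$ with nonnegative pivots, $x_k(t)>vt-a\sigma\sqrt{kt}$ with probability tending to one.
\end{lemma}

\begin{proof}
Fix $2\sqrt\gamma<a_1<a$, and then $\eps\in(0,1)$ with
\begin{equation}\label{margin}
h(a_1-2\eps)-2\eps\ge1+\eps .
\end{equation}
For nonzero $b\in B$ define the lags $Z_i=(vi\tau-\phi(b_{i\tau}))/\ell$. Then $Z_0\le0$. We must show that, with high probability, no $b$ has $Z_J\ge a_1J$.

\emph{Large steps are rare.} Put $\mu=2\eps^{-1}\log q$. Apply Lemma \ref{front}(2) with $\theta=\pm\mu\lambda^2/\ell$, which tends to zero. For any $A>0$ it gives
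\[\E\bigl[e^{\mu\lambda^2(|Z_i-Z_{i-1}|-A)_+}\mid\cF_{(i-1)\tau}\bigr]\le1+Ce^{\lambda^2(C\mu^2-\mu A)} .\]
Fix $A\in\eps\Z$ with $A\ge C\mu+1$. This choice does not depend on $\lambda$, and for large $\lambda$ the right side is at most $2$. So outside an event of probability at most $q^k2^Jq^{-2\lambda^2J}=o(1)$, every nonzero $b\in B$ satisfies
\begin{equation}\label{steps}
\sum_{i=1}^J(|Z_i-Z_{i-1}|-A)_+\le\eps J .
\end{equation}

\emph{Paths.} Say that $b$ follows the path $z_i=\eps\lceil Z_i/\eps\rceil$, and put $\Delta_i=z_i-z_{i-1}$. If $Z_J\ge a_1J$ and \eqref{steps} holds, then
\[z_0\le0,\qquad z_J\ge a_1J,\qquad\sum_i(|\Delta_i|-A-\eps)_+\le\eps J .\]
Call a path in $\eps\Z$ with these properties admissible. Both $|z_0|$ and $\sum|\Delta_i|$ are then at most $(A+2)J$. So there are at most $C_1^J$ admissible paths, where $C_1$ depends on $A$ and $\eps$ but not on $\lambda$.

For an admissible path put
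\[u_i=\min(\Delta_i-\eps,A),\qquad w_i=v(i-1)\tau-z_{i-1}\ell,\qquad y_i=w_i+v\tau-u_i\ell .\]
Then $\sum u_i\ge(a_1-2\eps)J$. A vector that follows the path satisfies
\begin{equation}\label{follow}
w_i\le\phi(b_{(i-1)\tau})<w_i+\eps\ell,\qquad\phi(b_{i\tau})\le y_i .
\end{equation}
Let $r_i=0$ if $u_i\le0$. Otherwise let
\[r_i=\min\bigl(\lambda^2h(A),\ R_{(i-1)\tau+\rho,\,i\tau}(w_i,y_i)\bigr).\]

\emph{Every admissible path has large total rank.} Call $i$ bad if $r_i<\lambda^2(h(u_i)-\eps)$. For a fixed path these events are independent. The positive $u_i$ lie in a fixed finite set. So by \eqref{block}, for any $\delta>0$ each $i$ is bad with probability at most $\delta$, once $\lambda$ and then $\tau$ are large.

The probability that some admissible path has more than $\eps J/h(A)$ bad indices is at most $(2C_1\delta^{\eps/h(A)})^J$. This tends to zero if $\delta$ is small. Outside this event, the convexity of $h$ and \eqref{margin} give, for every admissible path,
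\begin{equation}\label{total}
\sum_ir_i\ge\lambda^2\Bigl(\sum_ih(u_i)-2\eps J\Bigr)\ge(1+\eps)\lambda^2J .
\end{equation}

\emph{No vector follows such a path.} Fix $b$ and an admissible path. Use \eqref{follow} and apply Lemma \ref{refresh} in each block with $u_i>0$, conditionally on the earlier blocks. This gives
\[\E\bigl[\one\{b\text{ follows the path}\}\,q^{\sum r_i}\bigr]\le2^J .\]
The probability that some $b\in B$ follows an admissible path satisfying \eqref{total} is thus at most
$q^k(2C_1)^Jq^{-(1+\eps)\lambda^2J}$. Since $k<\lambda^2(J+1)$, this tends to zero when $q^{\eps\lambda^2}>2C_1$.
\end{proof}

\section{Mixing times}

It remains to insert the estimates for the lowest pivot into Corollary \ref{sandwich}.

\begin{theorem}\label{main}
Fix $q$ and let $n\to\infty$.
\begin{enumerate}
\item For fixed $k\ge1$ and $s\in\mathbb R$, we have $d_{n,k}(n/v+s\,c_q\sqrt n)\to1-G_k(s)$.
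\item If $k\to\infty$ and $k=o(n)$, then $t_{n,k}(\eps)=n/v+(2+o(1))c_q\sqrt{\gamma kn}$ for each $\eps\in(0,1)$.
\end{enumerate}
Both statements also hold for the walk started at the identity.
\end{theorem}

\begin{proof}
For (1), put $t=n/v+s\,c_q\sqrt n$, so that $n=vt-(s+o(1))\sigma\sqrt t$. Apply Corollary \ref{sandwich}(2) with $m=\lfloor n^{1/4}\rfloor$. By Proposition \ref{limit} and Lemma \ref{rank}, the distance from the identity has lower limit at least $\P(Y^k_k\le-s)=1-G_k(s)$.

Now take any sequence of initial states, with $B$ as in Corollary \ref{sandwich}(1). Along a subsequence, the initial pivots divided by $\sigma\sqrt t$ converge in $[0,\infty]$. Suppose that $k'$ of the limits are finite, and call them $\xi$. Let $B'\subset B$ be the subspace with these $k'$ lowest pivots. By Lemma \ref{front}(2), with high probability every vector of $B\setminus B'$ has front at least $n$ at time $t$. So $\P(x_k(t)<n)$ tends to $\P(Y^{k',\xi}_{k'}\le-s)$, or to $0$ if $k'=0$. By Lemma \ref{asep}(2) this is at most $1-G_k(s)$.

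For (2), put $t=n/v+a\,c_q\sqrt{kn}$ with $a>0$, so that $n=vt-(a+o(1))\sigma\sqrt{kt}$. If $a>2\sqrt\gamma$, then Lemma \ref{fast} and Corollary \ref{sandwich}(1) give $d_{n,k}(t)\to0$. If $a<2\sqrt\gamma$, apply Lemma \ref{slow} and Corollary \ref{sandwich}(2) with $m=2k=o(\sqrt{kt})$. The distance from the identity then tends to $1$.
\end{proof}

The profiles in the first part match the constant in the second.

\begin{corollary}\label{gue}
As $k\to\infty$, we have $G_k\bigl(\sqrt\gamma\,(2\sqrt k+zk^{-1/6})\bigr)\to F_{\mathrm{GUE}}(z)$.
\end{corollary}

\begin{proof}
For every integer $L\ge1$,
\[(1-q^{-L})\,\P(N(-s)\ge k+L)\le G_k(s)\le\P(N(-s)\ge k).\]
Since $\sqrt{k+L}-\sqrt k=o(k^{-1/6})$, both probabilities tend to $F_{\mathrm{GUE}}(z)$ by Lemma \ref{tw}. Let $L\to\infty$.
\end{proof}

The theorem also decides how many columns mix at the East time.

\begin{corollary}\label{iff}
Any $k=o(n)$ columns that include the last one have cutoff at time $n/v$. If instead $k\ge\delta n$ for a fixed $\delta>0$, then $\liminf t_{n,k}(\eps)/n>1/v$ for every $\eps\in(0,1)$. The latter applies in particular to the whole matrix.
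\end{corollary}

\begin{proof}
At time $(1+a)n/v$ with $a>0$, Lemmas \ref{rows} and \ref{front}(2) bound the distance for any $k$ columns by $Cnq^ke^{-c(a)n}$ with $c(a)>0$. This tends to zero when $k=o(n)$. The last column alone gives the matching lower bound.

Suppose that $k\ge\delta n$ and that $t_{n,k}(\eps)\le n/v+\delta_nn$ along a subsequence, with $\delta_n\to0$. Choose $k'\to\infty$ with $k'=o(n)$ and $\delta_nn=o(\sqrt{k'n})$. Projection does not increase total variation, so $t_{n,k'}(\eps)\le t_{n,k}(\eps)$. This contradicts Theorem \ref{main}(2).
\end{proof}

\end{document}
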